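# The Greene–Wu conjecture on bounded harmonic functions fails in every dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greene and Wu conjectured that a Cartan–Hadamard manifold with sectional curvature $K\le -c/r^2$ outside a compact set carries a nonconstant bounded harmonic function. We disprove this in every dimension $n\ge3$. On our examples even every positive harmonic function is constant. For $n\ge4$ they can satisfy $K\le-1$, or any other prescribed radial upper curvature bound. For $n=3$ they can satisfy any negative upper bound that tends to zero, however slowly.

## 1. Introduction

A Cartan–Hadamard manifold is a complete, simply connected Riemannian manifold with sectional curvature $K\le0$. Let $r$ be the distance from a fixed point.

**Conjecture** (Greene–Wu [GW]; see [ATU, Conjecture 1.2] and [N1]). *If $K\le-c/r^2$ outside a compact set, for some $c>0$, then there is a nonconstant bounded harmonic function.*

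### Previous results

For surfaces the conjecture is true, and the Dirichlet problem at infinity is solvable (Hsu–Kendall [HK]). Neel proved solvability on surfaces under the sharp bound $K\le-(1+\varepsilon)/(r^2\log r)$ [N1], and later under every radial upper bound that implies transience [N2].

In higher dimensions the known positive results need further hypotheses. Anderson [And] and Sullivan [S] solved the Dirichlet problem at infinity for pinched negative curvature, and Anderson–Schoen [AS] identified the Martin boundary with the sphere at infinity. Hsu [H] proved solvability when $K\le-1$ and $\mathrm{Ric}\ge-Ce^{(2-\varepsilon)r}$, and also under certain pairs of a quadratically decaying upper bound and a polynomial lower bound. Ji [J] identified the Martin boundary when $-Ce^{(2/3-\varepsilon)r}\le K\le-1$.

Ancona [Anc] and Borbély [B] constructed manifolds with $K\le-1$ on which the Dirichlet problem at infinity is not solvable. These still carry many bounded harmonic functions. Arnaudon, Thalmaier and Ulsamer [ATU] described all of them for a manifold of Borbély's type, and recorded that the existence question was open even under $K\le-1$. A recent preprint [O] gives a high-dimensional Kähler example with $K\le-1$ and no nonconstant bounded *holomorphic* function. That property does not exclude bounded harmonic functions, and we do not use [O].

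### New results

**Theorem A.** *Let $n\ge3$ and let $k:[0,\infty)\to(0,\infty)$ be continuous. If $n=3$, assume that $k(r)\to0$ as $r\to\infty$. Then $\mathbb R^n$ has a smooth complete metric with*
$$K\le-k(r)\quad\text{everywhere}$$
*on which every positive harmonic function is constant. If $k$ is bounded, the metric can be chosen stochastically complete.*

In particular, every bounded harmonic function is constant. Thus **the Greene–Wu conjecture holds only in dimension two**. In dimensions $n\ge4$, no radial upper curvature bound, however negative, forces a nonconstant bounded harmonic function to exist. This also answers Wu's question on bounded harmonic coordinates [ATU, Question 1.1] negatively for $n\ge4$. Cartan–Hadamard manifolds of dimension at least three are transient, so our examples have a Martin boundary, and it is a single point.

This behaviour is in fact typical in the sense of Baire. Let $\mathcal G_n$ be the space of Cartan–Hadamard metrics with $K\le-1$, written on $\mathbb R^n$ in normal coordinates, with the $C^\infty_{\rm loc}$ topology.

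**Theorem B.** *For $n\ge4$, the metrics on which every positive harmonic function is constant contain a dense $G_\delta$ subset of $\mathcal G_n$.*

We do not decide whether a three-dimensional example can satisfy the uniform bound $K\le-1$.

### The idea

On part of the manifold we use metrics
$$dr^2+f(r)^2\Big(dx^2+\sum_{i=1}^{n-2}\alpha_i(r,x)^2\,d\theta_i^2\Big).$$
For suitable convex $\alpha_i$, replacing $\alpha_i$ by $\alpha_i^N$ preserves the upper curvature bound. For large $N$ it forces Brownian motion to follow the gradient lines of $\prod\alpha_i$. Creating a drift by warping a circle is the idea of Ancona and Borbély. In the example analysed in [ATU], Brownian motion remembers which gradient line it follows, and this produces bounded harmonic functions.

We erase that memory. With two differently warped circles, gradient lines can be squeezed together. With one circle, they can be kept nearly parallel until the curvature has become negligible on the scale of their separation. In both cases we then switch off the strong drift, and Harnack's inequality makes the lines indistinguishable. We repeat this on infinitely many shells, with new coordinates each time.

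The proof is analytic. To handle unbounded positive functions we adapt the planar "corralling" argument of [N1].

## 2. Reduction to an extension statement

Fix $n$ and $k$ as in Theorem A. Put $m=n-2$, $\Sigma=S^{n-1}$ and $\mathbb T=(\mathbb R/\mathbb Z)^m$. Let $o$ be the origin of $\mathbb R^n$, let $r$ be the Euclidean radius, and let $B_R=\{r\le R\}$.

A smooth metric on $\mathbb R^n$ or $B_R$ is *polar* if it has the form $dr^2+g_r$ away from $o$. Then $r$ is the distance from $o$, so polar metrics on $\mathbb R^n$ are complete. A polar metric is *admissible* if $K<-k(r)$.

Harmonic functions on $B_R$ are taken to be smooth up to the boundary. The harmonic measure $\omega_p^R$ of an interior point $p$ of $B_R$ is a smooth positive density on $\Sigma$.

**Proposition 1.** *Let $g$ be admissible on $B_R$, let $p$ be an interior point, and let $\eta>0$. There are an admissible extension of $g$ to $\mathbb R^n$ and a radius $R'\ge R+1$ such that*
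$$u(p)\le(1+\eta)\,u(o)$$
*for every positive harmonic function $u$ on $B_{R'}$.*

**Proof of Theorem A.** Choose a dense sequence $p_j\in\mathbb R^n$ with $|p_j|<j$. Start with a metric of sufficiently negative constant curvature on $B_{R_1}$, where $R_1=1$. Given the metric on $B_{R_j}$, apply Proposition 1 with $p=p_j$ and $\eta=1/j$, and keep the result on $B_{R_{j+1}}$, where $R_{j+1}=R'$.

The union is an admissible metric on $\mathbb R^n$. Every positive harmonic function satisfies $u(p_j)\le(1+1/j)u(o)$ for all $j$. Hence $u\le u(o)$ everywhere, and $u$ is constant by the maximum principle. Stochastic completeness is checked at the end of §7. ∎

**Proof of Theorem B.** The space $\mathcal G_n$ consists of the polar metrics with $K\le-1$. They dominate the Euclidean metric by Rauch's theorem. So $\mathcal G_n$ is closed in the Fréchet space of smooth symmetric tensors, and is a Baire space.

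Let $\mathcal U(p,\eta)$ be the set of metrics for which $\omega_p^R<(1+\eta)\omega_o^R$ pointwise for some $R>|p|$. It is open, because these densities depend continuously on the metric.

It is also dense. A metric $g_{ij}(X)$ is the limit as $c\downarrow1$ of the polar metrics $g_{ij}(cX)$, which have $K\le-c^2$. Apply Proposition 1 to these, with $k=1$, with $\eta/2$ in place of $\eta$, and with $R$ arbitrarily large.

Now intersect the sets $\mathcal U(p_j,1/j)$ and argue as above. ∎

The rest of the paper proves Proposition 1.

## 3. Two preparations

The first lemma shows that it will suffice to average in one coordinate.

**Lemma 2.** *Let $\omega$ be a smooth signed density on $\Sigma$ with $\int\omega>0$. There is an embedded band $[-1,2]\times\mathbb T\subset\Sigma$, with coordinates $(x,\theta)$, such that $\omega\ge0$ outside $Z=(0,1)\times\mathbb T$ and, writing $\omega=\phi\,dx\,d\theta$ on the band,*
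$$\int_0^1\phi(x,\theta)\,dx>0\qquad\text{for every }\theta\in\mathbb T.$$

*Proof.* After subtracting a small multiple of the round density, we may assume that $\omega$ vanishes transversally. Then $\{\omega\ne0\}$ has finitely many components $U_0,\dots,U_q$, and we may assume $\omega>0$ on $U_0$.

The torus $\mathbb T$ embeds in $\Sigma$ as a hypersurface, so an embedded band exists. Moving it by a Möbius transformation, we arrange that $\Sigma\setminus U_0\subset Z$. Since $Z$ is connected and has dimension at least two, its compactly supported diffeomorphisms act multiply transitively. So we can also arrange that one segment $(0,1)\times\{\theta_0\}$ meets every $U_i$.

Choose smooth probability densities $\chi_i(x)$ and $\beta(\theta)$ such that $\chi_i\beta$ is supported in $U_i\cap Z$. Taking $\chi_0$ supported near $x=0$, we may assume $\operatorname{supp}\chi_0\times\mathbb T\subset U_0$.

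Let $\omega_0=c\,\omega$, where $c$ is a smooth function with $0<c\le1$ and $c=1$ near $\{\omega=0\}$. Put $a_i=\int_{U_i}(\omega-\omega_0)$. Let $E(\theta)$ be a smooth function strictly larger than the absolute value of the $x$-integral of $\omega_0$ over $[0,1]$. We can make $\int|\omega_0|$ and $\int E$ as small as we like. So we may assume that each $a_i$ has the sign of $\omega|_{U_i}$, and that $\int E<\min(a_0,\sum a_i)$. Set
$$\omega'=\omega_0+\Big[\chi_0(x)\Big(E(\theta)-\beta(\theta)\int E\Big)+\sum_{i=0}^q a_i\chi_i(x)\beta(\theta)\Big]dx\,d\theta .$$
This density is positive outside $Z$, and all its $x$-integrals are positive.

On each $U_i$, the densities $\omega$ and $\omega'$ have the same strict sign and the same integral, and they agree outside a compact subset. By Moser's theorem [M], in its compactly supported form on each $U_i$, there is a diffeomorphism $F$ of $\Sigma$ with $F^*\omega=\omega'$. Compose the embedding with $F$. ∎

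The second lemma changes the shape of the spheres while almost preserving the integrals of positive harmonic functions against a given density.

**Lemma 3.** *Let $g$ be admissible on $B_R$. Let $h$ be any metric on $\Sigma$, let $\omega$ be a smooth signed density, and let $\eta>0$. Then $g$ has an admissible extension to $\mathbb R^n$ with the following properties.*

1. *For $r\ge R+1$ it equals $dr^2+f(r)^2h$, where $H=f'/f$ satisfies $H\ge1$, $H'\ge0$ and $H^2>k$.*
2. *For every $r_1>R$ and every positive harmonic function $u$ on $B_{r_1}$,*
$$\Big|\int_\Sigma u(r_1,\cdot)\,\omega-\int_\Sigma u(R,\cdot)\,\omega\Big|\le\eta\,u(o).$$

*Proof.* Extend $g$ to any smooth polar metric $g^0=dr^2+h_r$ with $h_r=h$ for $r\ge R+1$. Let $S=\frac12h_r^{-1}\partial_rh_r$. For large $A$, choose a smooth nondecreasing function $H$ with
$$H=0\ \ (r\le R),\qquad H\ge A\ \ (r\ge R+1/A),\qquad H^2\ge k+1\ \ (r\ge R+1).$$
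Put $f=\exp\int_R^rH$, and use the metric $dr^2+f^2h_r$. Constants $C$ below are independent of $A$, $r_1$ and $u$.

*Curvature.* Every tangent plane has an orthonormal basis $f^{-1}X,\ a\partial_r+bf^{-1}Y$, where $X,Y$ are $h_r$-orthonormal and $a^2+b^2=1$. Let $K^0$ be the $g^0$-curvature of the plane spanned by $X$ and $a\partial_r+bY$. The Riccati, Gauss and Codazzi equations give
$$\begin{aligned}K={}&K^0-H^2-a^2H'-H\big((1+a^2)S_{XX}+b^2S_{YY}\big)\\&+2ab(f^{-1}-1)\,\mathcal C+b^2(f^{-2}-1)K_{h_r}(X,Y),\end{aligned}$$
where $\mathcal C$ is a mixed curvature component of $g^0$.

On a short interval $[R,R+\delta]$ we have $K^0\le-k-c$ for some $c>0$, and $S\ge0$ by Hessian comparison. There $1-f^{-1}\le\log f\le\delta H$, so
$$K\le K^0-H^2+C\delta H\le K^0+C^2\delta^2/4<-k,$$
provided $\delta$ is small. This choice of $\delta$ is independent of $A$.

On $[R+\delta,R+1]$ we have $K\le C+CH-H^2$. For $r\ge R+1$ we have $K\le-H^2+Cf^{-2}$. Both bounds are less than $-k$ when $A$ is large.

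*The integral estimate.* Write $\omega=\phi(r,\cdot)\,d\mathrm{vol}_{h_r}$, so that $\partial_r\phi=-\phi\operatorname{tr}S$. Put $w=f^{n-1}$ and
$$\zeta(r)=w(r)\int_r^{r_1}w^{-1}=\int_0^{r_1-r}\exp\Big(-(n-1)\int_r^{r+s}H\Big)\,ds .$$
On $[R,r_1]$ the function $\zeta$ is nonincreasing, and $0\le\zeta\le2/A$. For $G=\zeta\phi/w$, direct computation gives
$$w\,\Delta G=\zeta'\,\partial_r\phi+\zeta\big(\partial_r^2\phi+\operatorname{tr}S\,\partial_r\phi+f^{-2}\Delta_{h_r}\phi\big).$$
Since $\phi$ is independent of $r$ for $r\ge R+1$, it follows that $\int_R^{r_1}\sup_\Sigma|w\Delta G|\,dr\le C/A$. Green's formula gives
$$\int_{B_{r_1}\setminus B_R}u\,\Delta G=\int u(R,\cdot)\,\omega-\int u(r_1,\cdot)\,\omega-\zeta(R)\int_{\partial B_R}(u\,\partial_r\phi-\phi\,\partial_ru).$$
Also $\int_{\partial B_R}\phi\,\partial_ru=\int_{\partial B_R}u\,\partial_r\tilde\phi$, where $\tilde\phi$ is the harmonic extension of $\phi(R,\cdot)$ to $B_R$. With $\mu(r)=\int u(r,\cdot)\,d\mathrm{vol}_h$, we obtain
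$$\Big|\int u(r_1,\cdot)\,\omega-\int u(R,\cdot)\,\omega\Big|\le\frac CA\max_{[R,r_1]}\mu. \tag{1}$$

Apply (1) to the density $d\mathrm{vol}_h$, at every radius up to $r_1$. For large $A$ this gives $\max\mu\le2\mu(R)$. Finally $\mu(R)\le Cu(o)$, because $\omega_o^R$ is a fixed positive density. So (1) proves the claim for large $A$. ∎

## 4. Deformations that preserve the curvature bound

In §§4–6 we start from an admissible metric satisfying Lemma 3(1). We assume that $\Sigma$ contains a band $[-20,20]\times\mathbb T$ on which $h=dx^2+\sum d\theta_i^2$. Fix $r_1\ge R+2$ so large that
$$\lambda:=\frac1{50}\int_{r_1}^\infty f^{-2}\,dr\le\frac1{10}.$$
Note that $\lambda\to0$ as $r_1\to\infty$.

**A preliminary change when $n=3$.** This is the only place where we use $k\to0$. Choose $r_*>r_1+1$ so large that
$$k<\lambda^2/2\ \text{ on }[r_*,\infty),\qquad f(r_*)^{-2}\max|K_h|\le\lambda^2/2,\qquad \lambda f(r_*)e^{-\lambda(r_*-r_1)}\ge4 .$$
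Keeping $\lambda$ fixed, change $f$ smoothly on $(r_*,\infty)$ so that $H\ge\lambda$, $H'\ge-\lambda^2/2$, and $H=\lambda$ beyond some radius $r_{**}$. The sectional curvatures lie between $-(H'+H^2)$ and $f^{-2}K_h-H^2$, so the metric stays admissible. For some constant $\Lambda\ge4$,
$$\lambda f(r)=\Lambda e^{\lambda(r-r_1)}\qquad(r\ge r_{**}). \tag{2}$$
Both before and after the change, $\frac2\lambda\int_{r_*}^\infty f^{-2}\le(\lambda f(r_*))^{-2}\le1/16$.

In every dimension we now have
$$H\ge\lambda,\qquad \min(H^2,f''/f)>k\qquad(r\ge R+1). \tag{3}$$

Let $\mathcal B=[r_1-1,\infty)\times[-20,20]$, with metric $dr^2+f^2dx^2$. Gradients, Hessians and divergences below refer to $\mathcal B$. Put
$$\tau(r)=\frac2\lambda\int_r^\infty f^{-2},\qquad \tau_1=\tau(r_1).$$
Then $99\le\tau_1\le101$. Since originally $H\ge1$, we also have $\tau(r_1+1)\le100e^{-2}+1/16<14$.

Fix a smooth even function $\kappa$ with $\kappa=0$ on $[-5,5]$, $0\le\kappa''\le2$, and $\kappa''=2$ for $|x|\ge6$. Define
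$$Q_1=\tau(r)+x^2,\qquad Q_2=\tau(r)+\kappa(x).$$

A *profile* is a function $\alpha=\Phi(Q_1,Q_2)$, where $\Phi:(0,\infty)^2\to[1,\infty)$ has these properties:

- it is smooth, convex, and nonincreasing in each variable;
- it is independent of $Q_1$ for $Q_1\ge50$;
- it equals $1$ when $Q_1\ge50$ and $Q_2\ge\tau_1$.

Every profile equals $1$ for $r\le r_1$ and for $|x|\ge19$.

**Lemma 4.** *Let $\alpha_1,\dots,\alpha_m$ be profiles. Replace the metric on $\mathcal B\times\mathbb T$ by*
$$dr^2+f^2\Big(dx^2+\sum_i\alpha_i^2\,d\theta_i^2\Big).$$
*The result is an admissible metric on $\mathbb R^n$, unchanged on $B_{r_1}$.*

*Proof.* The result is smooth and polar. Put $A_i=f\alpha_i$ and $e_i=A_i^{-1}\partial_{\theta_i}$. The curvature operator of this multiply warped product is block diagonal. Its blocks are
$$-\frac{f''}f\ \text{ on }\Lambda^2T\mathcal B,\qquad-\frac{\operatorname{Hess}A_i}{A_i}\ \text{ on }T\mathcal B\wedge e_i,\qquad-\langle\nabla\log A_i,\nabla\log A_j\rangle\ \text{ on }e_i\wedge e_j .$$
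The first is less than $-k$ by (3).

For the second, define $\mathcal DQ=\operatorname{Hess}Q+H(dQ\otimes dr+dr\otimes dQ)$. Then
$$\frac{\operatorname{Hess}(f\alpha)}{f\alpha}=\frac{\operatorname{Hess}f}f+\frac{\mathcal D\alpha}\alpha .$$
The eigenvalues of $\operatorname{Hess}f/f$ are $f''/f$ and $H^2$, which exceed $k$. For $a=1,2$,
$$\mathcal DQ_a=(\tau''+2H\tau')\,dr^2+(\partial_x^2Q_a+ff'\tau')\,dx^2=\Big(\partial_x^2Q_a-\frac{2H}\lambda\Big)dx^2\le0 .$$
Hence $\mathcal D\alpha=\sum\Phi_{ab}\,dQ_a\otimes dQ_b+\sum\Phi_a\,\mathcal DQ_a\ge0$ for every profile.

For the third, $x\kappa'(x)\ge0$ implies $\langle\nabla Q_a,\nabla Q_b\rangle\ge0$. So $\langle\nabla\alpha_i,\nabla\alpha_j\rangle\ge0$. Since also $\partial_r\alpha_i\ge0$, we get $\langle\nabla\log A_i,\nabla\log A_j\rangle\ge H^2>k$. ∎

## 5. Funnels

We need a regularity statement at a curve where a weight vanishes.

**Lemma 5.** *Let $D$ be a neighbourhood of a point $X_0$ in a smooth Riemannian surface. Let $\rho$ be smooth on $D$, with $\rho(X_0)=0$ and $d\rho(X_0)\ne0$. For every $\varepsilon>0$ there is a neighbourhood $D'$ of $X_0$ with the following property. Every bounded solution $v\ge0$ of*
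$$\operatorname{div}(\rho^m\nabla v)=0\quad\text{in }D\cap\{\rho>0\}$$
*extends continuously to $D'\cap\{\rho\ge0\}$, and satisfies $\sup v\le(1+\varepsilon)\inf v$ there.*

*Proof.* In local coordinates $(\sigma,\rho)$ the equation is $\partial_i(\rho^ma^{ij}\partial_jv)=0$, with $(a^{ij})$ smooth and positive definite. Put $\tilde v(\sigma,Y)=v(\sigma,|Y|)$ for $Y\in\mathbb R^{m+1}$, and extend $(a^{ij})$ by the identity in the angular directions.

Away from the line $Y=0$, the function $\tilde v$ solves a uniformly elliptic divergence-form equation with bounded coefficients. That line has codimension $m+1\ge2$, so it has capacity zero. Since $\tilde v$ is bounded, Caccioppoli's inequality with cutoffs of vanishing energy shows that $\tilde v$ is a $W^{1,2}_{\rm loc}$ weak solution across the line.

The Harnack inequality and Hölder estimate of De Giorgi–Nash–Moser [GT, Theorems 8.20 and 8.22] now show that, on a small ball of radius $\delta$ about $X_0$, the oscillation of $\tilde v$ is at most $C\delta^\gamma$ times its infimum. The constants $C,\gamma>0$ do not depend on $v$. ∎

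The next proposition is the geometric core of the construction. It is important that $I$ depends only on $n$ and $\varepsilon$.

**Proposition 6.** *For every $\varepsilon>0$ there is $\ell=\ell(n,\varepsilon)\in(0,1/10]$ such that the following holds with $I=[1,1+\ell]$. If $\lambda\le\ell$, there are profiles $\alpha_1,\dots,\alpha_m$, a number $T>1$, and a smoothly embedded rectangle $\Omega=[\frac14,4]\times[-1,2]\subset\mathcal B$, with coordinates $(s,t)$, such that:*

* **(F1)** *The point $(s,0)$ has $r=r_1$ and $x=s$. Points with $t<0$ have $r<r_1$.*
* **(F2)** *On $\Omega$ we have $\nabla\log(\alpha_1\cdots\alpha_m)=b\,\partial_t$, where $b=0$ for $t\le0$ and $b>0$ for $t>0$.*
* **(F3)** *For $t<1$, every $\alpha_i<T$. For $t\ge1$, the $\alpha_i$ coincide. They equal $T$ at $t=1$ and exceed $T$ for $t>1$.*
* **(F4)** *Let $v\ge0$ solve*
$$\operatorname{div}\big(f^m(\alpha_1-T)^m\,\nabla v\big)=0 \tag{4}$$
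*on $(\frac14,4)\times(1,2)$, and be bounded near each point of $(\frac14,4)\times\{1\}$. Then $v$ extends continuously to that segment, and*
$$v(s',1)\le(1+\varepsilon)\,v(s,1)\qquad(s,s'\in I).$$

*Proof.* We use the regularized maximum $\widetilde\max(a,b)=\frac12\big(a+b+\varsigma(a-b)\big)$, where $\varsigma$ is smooth, even and convex, and $\varsigma(y)=|y|$ for $|y|\ge1$. It is convex, nondecreasing in each variable, and at least $\max(a,b)$, with equality when $|a-b|\ge1$.

On $|x|\le5$ we have
$$-\nabla Q_1=\frac2{\lambda f^2}(\partial_r-\lambda x\,\partial_x),\qquad-\nabla Q_2=\frac2{\lambda f^2}\,\partial_r .$$
In both constructions below, $\alpha_m>1$ on $\{r>r_1,\ |x|\le5\}$. By convexity, the corresponding $\Phi$ has nonzero differential there. So on this set $\nabla\log\prod\alpha_i$ is a positive multiple of
$$V=\partial_r-\vartheta\lambda x\,\partial_x,\qquad0\le\vartheta\le1. \tag{5}$$
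The function $\vartheta$ is smooth and vanishes for $r$ near $r_1$. Extend it by zero to $r\le r_1$.

For $s\in[\frac14,4]$, label by $s$ the trajectory of $V$ through the point $r=r_1$, $x=s$. Along these trajectories $0<x\le4$, so $Q_1<30$ once $r\ge r_1+1$. Each trajectory will cross the *wall* $\{\alpha_1=T\}$ once, transversally. We choose a parameter $t$ along them with $t=-1$ at $r=r_1-1$, $t=0$ at $r=r_1$, $t=1$ at the wall, and $t=2$ as far beyond the wall as needed.

This gives (F1) and (F2). The continuity in (F4) follows from Lemma 5. It remains to construct the profiles and to verify (F3) and the inequality in (F4).

**Case $n\ge4$: squeezing trajectories together.** Take $\ell=1/10$, and put
$$r_2=r_1+1+2/\lambda,\qquad \xi(r)=e^{-\lambda(r-r_1)/2}.$$
Let $j\ge2$ be a large parameter. Choose smooth functions $\sigma_1,\sigma_2\ge0$ on $[0,\infty)$ that are positive exactly on $[0,50)$ and $[0,\tau_1)$ respectively, and nonincreasing near $50$ and $\tau_1$ respectively. Require also that
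$$\sigma_1(Q)=e^{jQ}\quad(Q\le30),\qquad \sigma_2(\tau(r))=e^{j(\tau(r)+\xi(r)^2)}\quad(r_1+1\le r\le r_2).$$
Put $q_a(Q)=\exp\big(M\int_Q^\infty\sigma_a\big)$. Since $q_a''/q_a=M^2\sigma_a^2-M\sigma_a'$, both functions are convex for large $M$. Define the profiles
$$\alpha_1=\widetilde\max\big(q_1(Q_1)^{m-1},\,C(\tau(r_2)-Q_2)\big),$$
$$\alpha_2=\dots=\alpha_m=\widetilde\max\big(q_2(Q_2),\,C(\tau(r_2)-Q_2)\big).$$
For $r\le r_2$ each equals its first argument. Choose $C$ so large that each equals its second argument when $r\ge r_2+1/j$ and $|x|\le5$. With $T=C(\tau(r_2)-\tau(r_2+1))$, the wall is $r=r_2+1$, and (F3) holds.

Along a trajectory put $z=\log(x/\xi(r))$. Then $z(r_1)=\log s$, and $dz/dr=\lambda(\frac12-\vartheta)$ has absolute value at most $\lambda/2$. On $[r_1+1,r_2]$ we have $\vartheta=\sigma_1(Q_1)/(\sigma_1(Q_1)+\sigma_2(Q_2))$, and therefore
$$\frac{dz}{dr}=-\frac\lambda2\tanh\Big(\frac j2\,\xi^2\,(e^{2z}-1)\Big).$$

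If $s\in I$, then $|z(r_1+1)|\le3/20$. Given $\delta>0$, for large $j$ the quantity $|z|$ decreases at rate at least $\lambda/4$ on this interval whenever $|z|\ge\delta$. The interval has length $2/\lambda$. So $z(r_2)\to0$ as $j\to\infty$, uniformly for $s\in I$.

If instead $s=\frac14$ or $s=4$, then $z$ keeps its sign up to $r_2$, and
$$|z(r_2)|\ge\log4-1-\lambda/2>0.3 .$$
After $r_2$, the value of $\log x$ changes by at most $\lambda/j\le0.05$ along any trajectory.

Consequently $\Omega$ can be chosen to contain in its interior the fixed rectangle
$$\{\,r_2+1\le r\le r_2+2,\ \ |\log(x/\xi(r_2))|\le1/5\,\},$$
while $I\times\{1\}$ shrinks to the point $X_0=(r_2+1,\xi(r_2))$ as $j\to\infty$. On that rectangle, (4) is the equation $\operatorname{div}(\rho^m\nabla v)=0$ with $\rho=f\cdot(\tau(r_2+1)-\tau)$. This equation does not depend on $j$. Lemma 5 gives (F4) for large $j$.

**Case $n=3$: waiting for the curvature to decay.** Choose a smooth, convex, nonincreasing function $q$ on $[0,\infty)$ with $q>1$ on $[0,\tau_1)$ and $q=1$ on $[\tau_1,\infty)$. Put $C=q(0)+1$ and
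$$\alpha_1=\widetilde\max\big(q(Q_2),\,C(50-Q_1)\big).$$
This is a profile. It equals $C(50-Q_1)$ where $Q_1\le49$, and is at most $C$ elsewhere. So $\vartheta=1$ along our trajectories for $r\ge r_1+1$, and there
$$x=s\,e^{\lambda c(s)}e^{-\lambda(r-r_1)},\qquad0\le c(s)\le1. \tag{6}$$

For $r\ge r_{**}$ put $y=1/(\lambda f)$. Then $\tau=y^2$, and the metric of $\mathcal B$ is $\lambda^{-2}(dx^2+dy^2)/y^2$. In the rest of this proof, distances refer to the hyperbolic metric $(dx^2+dy^2)/y^2$.

Let $a=y(r_{**})/2\le1/8$ and $T=C(50-a^2)$. Then $\{\alpha_1\ge T\}$ is the half-disc $x^2+y^2\le a^2$. Every trajectory enters it, and (F3) holds. The wall is a hyperbolic geodesic. The weight $f(\alpha_1-T)$ is a constant multiple of
$$\frac{a^2-x^2-y^2}{2ay}=\sinh(\text{distance to the wall}).$$
Thus, on a hyperbolic half-disc of radius $1/2$ centred on the wall, (4) is one fixed equation up to isometry. By Lemma 5 there is $\ell\in(0,1/10]$, depending only on $\varepsilon$, such that its bounded nonnegative solutions satisfy $\sup v\le(1+\varepsilon)\inf v$ within distance $2\ell$ of the centre.

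By (2) and (6), for $r\ge r_{**}$ trajectory $s$ is the ray $x/y=\Lambda se^{\lambda c(s)}\ge1$. It stays at the constant distance
$$d(s)=\operatorname{arcsinh}\big(\Lambda se^{\lambda c(s)}\big)$$
from the $y$-axis. The derivative of $\operatorname{arcsinh}(e^z)$ lies in $[1/\sqrt2,1]$ for $z\ge0$. Hence
$$\frac{|\log s|-\lambda}{\sqrt2}\le|d(s)-d(1)|\le|\log s|+\lambda .$$

Let $X_0$ be the point where trajectory $s=1$ meets the wall. For $s=\frac14$ and $s=4$ the lower bound exceeds $1/2$. So $\Omega$ can be chosen to contain in its interior the closed half-disc of radius $1/2$ about $X_0$ beyond the wall. Distance from the $y$-axis is an arclength parameter on the wall, so the upper bound places $I\times\{1\}$ within distance $\ell+\lambda\le2\ell$ of $X_0$. This proves (F4). ∎

## 6. Harmonic functions in a funnel

Fix the data of Proposition 6. For each integer $N\ge1$, choose a smooth, convex, increasing function $P_N$ on $[1,\infty)$ such that
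$$P_N(y)=y^N\ \text{ on }[1,T],\qquad P_N\text{ is affine on }[T+1/N,\infty).$$
By convexity, the affine piece has the form $c_N(y-T_N)$ with $T-T/N\le T_N\le T+1/N$. The functions $P_N(\alpha_i)$ are profiles. Let $g_N$ be the admissible metric they define by Lemma 4. Fix $R'$ with $\Omega\subset\{r<R'\}$.

**Proposition 7.** *For each $N$, let $u_N$ be positive and $g_N$-harmonic on $B_{R'}$, with $u_N(o)=1$. For smooth $\psi\ge0$ on $\mathbb T$, put $v_N^\psi=\int_{\mathbb T}u_N\psi\,d\theta$. Then, in the coordinates $(s,t)$, the functions $v_N^1$ are uniformly bounded on $I\times\{0\}$, and*
$$\liminf_{N\to\infty}\big[(1+\varepsilon)\,v_N^\psi(s,0)-v_N^\psi(s',0)\big]\ge0\qquad(s,s'\in I).$$

*Proof.* On $\mathcal B\times\mathbb T$,
$$\Delta_{g_N}=L_N+\sum_i\big(fP_N(\alpha_i)\big)^{-2}\partial_{\theta_i}^2,\qquad L_N=\Delta_{\mathcal B}+\Big\langle\nabla\log\Big(f^m\prod_iP_N(\alpha_i)\Big),\nabla\,\cdot\,\Big\rangle .$$
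Integrating over $\mathbb T$ gives, on $\Omega$,
$$L_Nv_N^1=0,\qquad|L_Nv_N^\psi|\le C_\psi\,v_N^1\sum_iP_N(\alpha_i)^{-2}. \tag{7}$$

Let $L_0=\Delta_{\mathcal B}+mH\partial_r$. By (F2) and (F3),
$$L_N=L_0+b_N\,\partial_t,\qquad b_N\ge0\ \text{ on }\Omega,\qquad b_N=Nb\ \text{ for }t<1. \tag{8}$$
On compact subsets of $\{t>1\}$, the coefficients of $L_N$ converge smoothly to those of the weighted Laplacian in (4), and $P_N(\alpha_i)\to\infty$.

**Step 1: $v_N^1$ is bounded on compact subsets of $(\frac14,4)\times[-\frac12,2)$, uniformly in $N$.**

The metric on $B_{r_1}$ does not depend on $N$. So Harnack's inequality bounds $v_N^1$ on $\{t=-\frac12\}$.

Fix $t_1\in(1,2)$, $s_0\in(\frac14,4)$ and a small $\delta>0$. Put
$$\gamma=t+\tfrac34-3(s-s_0)^2/\delta^2,\qquad U=\{\gamma>0,\ t\le t_1\}\subset\{|s-s_0|<\delta\}.$$
Since $d\gamma\ne0$, the function $\Psi=e^{C\gamma}-1$ satisfies $L_0\Psi\ge0$ on $U$ for large $C$. As $\partial_t\Psi>0$, (8) gives $L_N\Psi\ge0$ for all $N$.

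Choose $M$, independent of $N$, with $v_N^1<M\Psi$ at $(s_0,-\frac12)$. Consider the component of $\{v_N^1<M\Psi\}\cap U$ containing this point. It must meet $\{t=t_1\}$. Otherwise the subsolution $M\Psi-v_N^1$ would be positive inside it and zero on its boundary. Hence the strip $|s-s_0|<\delta$ contains an arc crossing from $t=-\frac12$ to $t=t_1$ on which $v_N^1\le M\sup_U\Psi$.

Take two such arcs, one near $s=\frac14$ and one near $s=4$. Near $t=t_1$ the coefficients of $L_N$ are uniformly bounded, so Harnack's inequality bounds $v_N^1$ on the segment joining their upper endpoints. Now $v_N^1$ is uniformly bounded on the whole boundary of the region enclosed by the two arcs and the lines $t=-\frac12$ and $t=t_1$. The maximum principle completes Step 1.

**Step 2: the limit beyond the wall.**

Write $v_N=v_N^\psi$. By Step 1 and (7), both $v_N$ and $L_Nv_N$ are uniformly bounded on the compact sets of Step 1. Moreover $L_Nv_N\to0$ locally uniformly on $(\frac14,4)\times(1,2)$. By interior elliptic estimates, every subsequence has a further subsequence converging locally uniformly there to a solution $v\ge0$ of (4). By Step 1, (F4) applies to $v$. We work along such a subsequence.

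**Step 3: $v_N(s_0,0)\to v(s_0,1)$ for every $s_0\in I$.**

Fix $a\in(0,\frac12)$. Choose $C_2$ with $L_0e^{C_2t}>0$ on $\Omega$. Then choose $C_1$ so large that
$$L_0\big[(s-s_0)^2/a^2-C_1e^{C_2t}\big]\le-1,\qquad C_1(1-e^{-C_2a})\ge1 .$$
For $\delta\in(0,\frac14)$, choose a smooth function $\chi(t)$ with $0<\chi\le1$, equal to $1$ outside $(\delta,1-\delta)$, and with $\int_0^1\chi\le3\delta$. On the rectangle $\mathcal R=[s_0-a,s_0+a]\times[-a,1+\delta]$ put
$$\Theta(s,t)=\frac{(s-s_0)^2}{a^2}+C_1C_2\int_t^{1+\delta}e^{C_2t'}\chi(t')\,dt' .$$
Then $\Theta\ge0$ and $\partial_t\Theta<0$. Also $\Theta\ge1$ on the bottom and lateral sides of $\mathcal R$, and $\Theta(s_0,0)\le C_a\delta$.

For $t\notin(\delta,1-\delta)$ we have $L_N\Theta\le L_0\Theta\le-1$. For $t\in[\delta,1-\delta]$ we have $b_N\partial_t\Theta\to-\infty$ uniformly. So $L_N\Theta\le-1$ on all of $\mathcal R$ for large $N$. The maximum principle, with the bounds on $v_N$ and $L_Nv_N$, gives
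$$|v_N(s_0,0)-v(s_0,1)|\le\max_{|s-s_0|\le a}|v_N(s,1+\delta)-v(s_0,1)|+C_a'\,\delta,$$
where $C_a'$ is independent of $N$ and $\delta$. Let $N\to\infty$, then $\delta\to0$, then $a\to0$. The continuity of $v$ at $(s_0,1)$ proves Step 3.

Thus every subsequence has a further subsequence along which the bracket in the proposition tends to $(1+\varepsilon)v(s,1)-v(s',1)$. This is nonnegative by (F4). ∎

## 7. Proof of Proposition 1

It suffices to prove the statement with $3\eta$ in place of $\eta$. The signed density
$$\omega=(1+\eta)\,\omega_o^R-\omega_p^R$$
has integral $\eta>0$. We make the following choices, in this order.

1. Choose a band by Lemma 2. On it write $\omega=(\phi_+-\phi_-)\,dx\,d\theta$, with $\phi_\pm$ smooth and positive. By compactness of $\mathbb T$, there is $\varepsilon>0$ with $\int_0^1\phi_+\,dx\ge(1+\varepsilon)^2\int_0^1\phi_-\,dx$ for all $\theta$.

2. Take $\ell$ and $I$ from Proposition 6. Reparametrize $x$ so that $[-1,2]$ becomes $[-20,20]$ and $[0,1]$ becomes $I$. Transform $\phi_\pm$ as densities. Then $\omega\ge0$ outside $I\times\mathbb T$, and
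$$\int_I\Big(\frac{\phi_+}{1+\varepsilon}-(1+\varepsilon)\phi_-\Big)dx\ge0\qquad\text{for all }\theta. \tag{9}$$

3. Choose a metric $h$ on $\Sigma$ that equals $dx^2+\sum d\theta_i^2$ on the band. Apply Lemma 3 to $g$, $h$, $\omega$ and $\eta$.

4. Choose $r_1\ge R+2$ so large that $\lambda\le\ell$. Construct $g_N$ and $R'$ as in §§4–6. These constructions do not change the metric on $B_{r_1}$.

We claim that, for some $N$, every positive $g_N$-harmonic function on $B_{R'}$ satisfies
$$\int_\Sigma u(r_1,\cdot)\,\omega\ge-\eta\,u(o). \tag{10}$$
Suppose not, and choose for each $N$ a violating function $u_N$ with $u_N(o)=1$. In the coordinates $(r,x,\theta)$, define for $s\in I$
$$\begin{aligned}D_N(s)={}&\int_{\mathbb T}u_N(r_1,s,\theta)\,(\phi_+-\phi_-)(s,\theta)\,d\theta\\&-\int_{\mathbb T}u_N(r_1,1,\theta)\Big(\frac{\phi_+}{1+\varepsilon}-(1+\varepsilon)\phi_-\Big)(s,\theta)\,d\theta .\end{aligned}$$
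By Proposition 7, the $D_N$ are uniformly bounded. Applying that proposition with $\psi=\phi_+(s,\cdot)$ and with $\psi=\phi_-(s,\cdot)$ gives $\liminf D_N(s)\ge0$ for every $s\in I$. By (9), the sign of $\omega$ outside $I\times\mathbb T$, and Fatou's lemma,
$$\liminf_{N\to\infty}\int_\Sigma u_N(r_1,\cdot)\,\omega\ \ge\ \liminf_{N\to\infty}\int_ID_N(s)\,ds\ \ge\ 0 .$$
This contradiction proves the claim.

For that $N$, combining (10) with Lemma 3(2) gives
$$(1+\eta)u(o)-u(p)=\int_\Sigma u(R,\cdot)\,\omega\ge-2\eta\,u(o).$$
Hence $u(p)\le(1+3\eta)u(o)$. This proves Proposition 1. ∎

**Stochastic completeness.** Suppose $k$ is bounded. In Lemma 3 we may then take $H=A$ for all $r\ge R+1/A$. In choice 4 above we may take $r_1\ge R+1+2nA$. Each stage of the construction then contains a shell of width $2nA$ on which $\Delta r=(n-1)A$.

Start Brownian motion on the middle sphere of this shell. Until it leaves the shell, its radial displacement is $W_t+(n-1)At/2$, where $W$ is a standard real Brownian motion. So it stays in the shell for a unit of time with probability at least $\mathbb P(\sup_{t\le1}|W_t|\le1)>0$, a bound independent of the stage. By the strong Markov property and the conditional Borel–Cantelli lemma, this almost surely happens at infinitely many stages. The lifetime is therefore infinite. This completes the proof of Theorem A. ∎

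## References

[Anc] A. Ancona, *Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature*, Rev. Mat. Iberoamericana 10 (1994), 189–220.

[And] M. T. Anderson, *The Dirichlet problem at infinity for manifolds of negative curvature*, J. Differential Geom. 18 (1983), 701–721.

[AS] M. T. Anderson and R. Schoen, *Positive harmonic functions on complete manifolds of negative curvature*, Ann. of Math. 121 (1985), 429–461.

[ATU] M. Arnaudon, A. Thalmaier and S. Ulsamer, *Existence of non-trivial harmonic functions on Cartan–Hadamard manifolds of unbounded curvature*, Math. Z. 263 (2009), 369–409; arXiv:0802.0966.

[B] A. Borbély, *The nonsolvability of the Dirichlet problem on negatively curved manifolds*, Differential Geom. Appl. 8 (1998), 217–237.

[GT] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

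[GW] R. E. Greene and H. Wu, *Function Theory on Manifolds Which Possess a Pole*, Lecture Notes in Math. 699, Springer, 1979.

[H] E. P. Hsu, *Brownian motion and Dirichlet problems at infinity*, Ann. Probab. 31 (2003), 1305–1319.

[HK] P. Hsu and W. S. Kendall, *Limiting angle of Brownian motion in certain two-dimensional Cartan–Hadamard manifolds*, Ann. Fac. Sci. Toulouse Math. (6) 1 (1992), 169–186.

[J] R. Ji, *The asymptotic Dirichlet problems on manifolds with unbounded negative curvature*, arXiv:1401.2476.

[M] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965), 286–294.

[N1] R. W. Neel, *Brownian motion and the Dirichlet problem at infinity on two-dimensional Cartan–Hadamard manifolds*, arXiv:0912.0330.

[N2] R. W. Neel, *Geometric and Martin boundaries of a Cartan–Hadamard surface*, arXiv:1910.04719.

[O] OpenAI, *One-sided negative sectional curvature and the holomorphic Liouville property*, preprint, September 2026, github.com/openai/math.

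[S] D. Sullivan, *The Dirichlet problem at infinity for a negatively curved manifold*, J. Differential Geom. 18 (1983), 723–732.
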